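\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{mathtools,amssymb,amsthm,mathrsfs}
\usepackage{tikz-cd}
\usepackage{hyperref}

\newcommand{\sO}{\mathscr{O}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\sExt}{\mathcal{E}xt}
\newcommand{\Db}{D^b_{\mathrm{coh}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\id}{id}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

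\title{Traces and the birational invariance of snc ideal sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof that the derived direct images of $\sO_X(-\Delta_X)$ and $\omega_X(\Delta_X)$ are invariant under thrifty proper birational equivalences of simple normal crossing pairs over an excellent noetherian base. Godfrey stated this theorem subject to a conjecture on normal Macaulayfications. Our proof is unconditional and uses traces of perfect complexes. The case of an empty boundary is proved along the way.
\end{abstract}

\section{Introduction}

In characteristic $0$, the birational invariance of the cohomology of the structure sheaf follows from resolution of singularities. Chatzistamatiou and R\"ulling proved it without resolution in two settings: for properly birational smooth schemes over a perfect field \cite[Thm.~3.2.8]{CR11}, and for projective birational morphisms of excellent regular schemes \cite[Thm.~1.1]{CR15}. They asked whether it holds for all properly birational regular schemes over an excellent base \cite[\S1]{CR15}. Amazeen has since treated smooth schemes over an excellent Dedekind domain \cite{Ama}.

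This article concerns the version for pairs formulated by Godfrey \cite{God}. We recall the terminology, which is adapted from \cite[\S2.5]{Kol}. All schemes are noetherian.

\begin{definition}
An \emph{snc pair} is a regular excellent scheme $X$ with a divisor $\Delta_X=\sum_{i=1}^N D_i$ such that each nonempty $D_J=\bigcap_{j\in J}D_j$ is regular of pure codimension $|J|$. Its \emph{strata} are the components of the schemes $D_J$, including $D_\emptyset=X$. We allow the $D_i$ to be disconnected or empty.
\end{definition}

\begin{definition}
Let $V$ be a reduced excellent scheme and $\Delta$ a reduced Weil divisor with no component in the singular locus. A proper birational morphism $r\colon Z\to V$ is \emph{thrifty} if it is an isomorphism over the generic point of each stratum of the snc locus of $(V,\Delta)$, and a local isomorphism at the generic point of each stratum of the snc locus of $(Z,r_*^{-1}\Delta)$.
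\end{definition}

\begin{theorem}[{compare with \cite[Thm.~1.12]{God}}]\label{thm:main}
Let $S$ be an excellent noetherian scheme, and let $(X,\Delta_X)$ and $(Y,\Delta_Y)$ be snc pairs with separated finite type morphisms $f\colon X\to S$ and $g\colon Y\to S$. Let
\[
X\xleftarrow{\ r\ }Z\xrightarrow{\ s\ }Y
\]
be thrifty proper birational morphisms with $fr=gs$ and $r_*^{-1}\Delta_X=s_*^{-1}\Delta_Y$. Then
\[
Rf_*\sO_X(-\Delta_X)\simeq Rg_*\sO_Y(-\Delta_Y)
\quad\text{and}\quad
Rf_*\omega_X(\Delta_X)\simeq Rg_*\omega_Y(\Delta_Y).
\]
\end{theorem}

A dualizing sheaf is unique only up to a line bundle. As is implicit in \cite{God}, the second assertion refers to compatible choices, that is, to invertible sheaves with $r^!\omega_X\simeq s^!\omega_Y$. The sheaves obtained from a dualizing complex on $S$ by applying $f^!$ and $g^!$ are compatible.

The statement in \cite{God} has one more hypothesis, the conjectural existence of normal Macaulayfications that preserve the regular locus. (See \cite{Mac} for recent work on normal Macaulayfication.) The argument there builds a semi-simplicial scheme from such modifications. To each term it applies the assertion, quoted from \cite[Thm.~1.4]{Kov}, that $Rr_*\sO_Z\simeq\sO_X$ when $r$ is projective and birational, $X$ is regular, and $Z$ is normal and Cohen--Macaulay. An example of Ma, presented by Ishii and Yoshida \cite[\S3]{IY}, shows that this assertion fails for $X=\mathbb{A}^3_{\mathbb{C}}$.

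We use no Macaulayfications, no semi-simplicial schemes and no earlier invariance theorem. The main tools are additivity of traces, base change, flattening by a blowup and Grothendieck duality. With empty boundaries, the result answers the question of Chatzistamatiou and R\"ulling above. It also makes the application to rational pairs unconditional.

\begin{corollary}[{compare with \cite[Cor.~2.86]{Kol} and \cite[Thm.~1.16]{God}}]\label{cor:rational}
If one thrifty resolution of a pair with reduced boundary is rational, then so are all the others.
\end{corollary}

\subsection{Overview}

Since $X$ is regular, the algebra $Rr_*\sO_Z$ is a perfect complex, and the trace of multiplication is a morphism $t_r\colon Rr_*\sO_Z\to\sO_X$. Bhatt observed that this trace splits the pullback map; see \cite[Lem.~2.4]{DLMV}. For empty boundaries, our isomorphism is pullback along $s$ followed by $t_r$, and its inverse is obtained by exchanging $r$ and $s$.

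As in \cite{CR11} and \cite[Thm.~1.4]{CR15}, the composite is governed by a fiber product, here $Z\times_YZ$, and the task is to show that only the diagonal contributes. We replace the cycle classes and fundamental classes of those papers by traces of coherent complexes. Traces are additive, so components of any dimension can be discarded by d\'evissage. This is done in Section~\ref{sec:traces}.

In Section~\ref{sec:snc} we add the boundary one divisor at a time. That induction was proposed in \cite[\S1.1]{God} and set aside because a certain square was not known to commute. Here a discrepancy estimate defines all the maps before the induction starts, and their compatibility can be checked at generic points. Section~\ref{sec:rational} proves Corollary~\ref{cor:rational}.

\section{Traces of perfect complexes}\label{sec:traces}

We regard derived categories of quasi-coherent complexes as stable $\infty$-categories. Tensor products are derived, and equality of morphisms means equality in the homotopy category. For a morphism $\pi$ we write $\pi^\sharp\colon\sO\to R\pi_*\sO$ for pullback of functions.

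\subsection{Morphisms determined at generic points}

We begin with an elementary variant of a uniqueness principle from \cite[\S2]{CR15}.

\begin{lemma}\label{lem:generic}
Let $D$ be a regular closed subscheme of a regular scheme $X$, possibly $D=X$, and let $L$ be an invertible $\sO_D$-module. Let $T$ be integral, and let $p\colon T\to D\subseteq X$ be proper and birational onto its image. For every coherent sheaf $M$ on $T$:
\begin{enumerate}
\item[(i)] $\Hom_X(Rp_*M[k],L)=0$ for $k>0$;
\item[(ii)] a morphism $Rp_*M\to L$ on $X$ is zero if the induced map $p_*M\to L$ is zero at the generic points of $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $b>0$ and let $x$ lie in the support of $R^bp_*M$. The fiber over $x$ has dimension at least $b$, so it contains a point $z$ whose residue field has transcendence degree at least $b$ over $k(x)$. This point is not the generic point of $T$. The dimension inequality \cite[Thm.~15.5]{Mat} gives
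\[
b+1\le b+\dim\sO_{T,z}\le\dim\sO_{p(T),x}\le\dim\sO_{D,x}=\depth L_x .
\]
Hence $\sExt^j_X(R^bp_*M,L)=0$ for $j\le b$, and so $\Ext^j_X(R^bp_*M,L)=0$ for $j\le b$. It follows that $\Hom_X((\tau_{>0}Rp_*M)[k],L)=0$ for $k\ge0$. Thus $\Hom_X(Rp_*M[k],L)$ injects into $\Hom_X(p_*M[k],L)$ for $k\geq 0$, which gives both statements.
\end{proof}

\subsection{Definitions and basic properties}

For the rest of this section, $X$ is regular, integral and separated. Every object of $\Db(X)$ is perfect. Moreover, $X$ and all schemes projective over it have ample families of line bundles. On these schemes, perfect complexes and morphisms between them can therefore be represented by bounded complexes of vector bundles and chain maps \cite[2.1.2, 2.3.1]{TT}.

An \emph{action} of a complex $A$ on a complex $K$ is any morphism $\mu\colon A\otimes K\to K$. If $K$ is perfect, its \emph{trace} is the composite
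\[
\tr(\mu)\colon A\longrightarrow R\sHom(K,K)\simeq K^\vee\otimes K\longrightarrow\sO .
\]
This makes sense on any scheme, is natural in $A$, and commutes with derived pullback.

An action on a fiber sequence $K'\to K\to K''$ is a morphism of fiber sequences from $A\otimes K'\to A\otimes K\to A\otimes K''$ to it, homotopies included. For perfect complexes on $X$, its three components satisfy the classical additivity formula (compare \cite[V.3.7]{Ill})
\begin{equation}\label{eq:add}
\tr(\mu)=\tr(\mu')+\tr(\mu'').
\end{equation}
Indeed, represent the fiber sequence by a short exact sequence of bounded complexes of vector bundles. The action is classified by a morphism from $A$ to the homotopy fiber product $\sEnd(K')\times_{\sHom(K',K)}\sEnd(K)$. Since $\sEnd(K)\to\sHom(K',K)$ is termwise surjective, this is the subcomplex of $\sEnd(K)$ preserving $K'$. On that subcomplex, \eqref{eq:add} is the formula for the trace of a block triangular matrix.

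Let $p\colon W\to T$ be proper. An action $\mu$ of $A$ on $F$ over $W$ induces an action $Rp_*\mu$ of $Rp_*A$ on $Rp_*F$, and likewise for actions on fiber sequences.

\begin{definition}
If $Rp_*F$ is perfect, we write
\[
t_p(F)\colon Rp_*\sO_W\longrightarrow\sO_T
\]
for the trace of the natural action of $Rp_*\sO_W$ on $Rp_*F$. We abbreviate $t_p(\sO_W)$ to $t_p$.
\end{definition}

The morphism $t_p$ is the identity over any open set where $p$ is an isomorphism. When $T=X$, the trace $t_p(F)$ is defined for all $F\in\Db(W)$ and is additive in $F$ by \eqref{eq:add}. For a proper morphism $\pi\colon W'\to W$ and $F'\in\Db(W')$ we then have
\begin{equation}\label{eq:push}
t_p(R\pi_*F')=t_{p\pi}(F')\circ Rp_*(\pi^\sharp),
\end{equation}
because $\sO_W$ acts on $R\pi_*F'$ through $\pi^\sharp$.

We will need base change along one morphism that is not flat. For this reason we allow $W$ to be a derived scheme with $\sO_W\in\Db(W)$. Here $\Db(W)$ consists of the complexes with finitely many nonzero cohomology sheaves, each coherent on the underlying classical scheme $W_0$, and properness refers to $W_0$. All other schemes are classical. We use two standard facts \cite[\S3.1]{Toe}. By truncation, each object of $\Db(W)$ is a finite extension of shifts of coherent sheaves on $W_0$. Also, quasi-coherent base change holds for derived fiber products of noetherian schemes with no flatness assumption.

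\subsection{Transitivity and vanishing}

\begin{lemma}\label{lem:trans}
Let $T$ be integral, and let $p\colon T\to X$ be proper and birational onto its image. Let $q\colon W\to T$ be proper, and suppose $Rq_*\sO_W$ is represented by a bounded complex of vector bundles. Then $t_{pq}=t_p\circ Rp_*(t_q)$.
\end{lemma}

\begin{proof}
We show that every action $\mu\colon A\otimes G\to G$ on a bounded complex $G$ of vector bundles on $T$ satisfies
\begin{equation}\label{eq:trans}
\tr(Rp_*\mu)=t_p\circ Rp_*(\tr\mu).
\end{equation}
The lemma is the case of $Rq_*\sO_W$ acting on itself.

By naturality in $A$, it suffices to treat the evaluation action of the complex $\sE=\sEnd(G)$. Let $\sE^{\ge0}$ be the subcomplex formed by the terms of nonnegative degree. The quotient $\sE/\sE^{\ge0}$ is a finite extension of the complexes $\sE^{-k}[k]$ with $k>0$. By Lemma~\ref{lem:generic}(i), the restriction map
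\[
\Hom(Rp_*\sE,\sO_X)\longrightarrow\Hom(Rp_*\sE^{\ge0},\sO_X)
\]
is injective, so we may take $A=\sE^{\ge0}$.

This complex preserves every subcomplex $G^{\ge j}$, and it acts on the graded piece $G^j[-j]$ through the projection $\sE^{\ge0}\to\sE^0\to\sEnd(G^j)$. Each side of \eqref{eq:trans} is thus the alternating sum of the corresponding expressions for the $G^j$: the left side by \eqref{eq:add}, and the right side by the definition of the trace of a complex.

We are reduced to a vector bundle $G$ and the sheaf $A=\sEnd(G)$. By Lemma~\ref{lem:generic}(ii) we may replace $X$ by a dense open subset. Then $p$ is an isomorphism or $T$ is empty, and \eqref{eq:trans} is clear.
\end{proof}

\begin{lemma}\label{lem:vanish}
Let $p\colon W\to X$ be proper. If the support of $F\in\Db(W)$ does not meet the generic fiber of $p$, then $t_p(F)=0$.
\end{lemma}

\begin{proof}
We use noetherian induction on the support. By additivity and d\'evissage, we may assume that $F=\sO_V$ for an integral closed subscheme $V\subseteq W_0$, and that the lemma holds for complexes supported on proper closed subsets of $V$.

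Give $B=p(V)\subsetneq X$ its reduced structure. The morphism $V\to B$ is flat over a dense open subset of $B$. By Raynaud--Gruson flattening \cite[I, 5.2.2]{RG}, there is a blowup $T\to B$, centered outside that subset, such that the strict transform $V'$ of $V$ is flat over $T$. We obtain a commutative square of proper morphisms
\[
\begin{tikzcd}
V' \arrow[r,"\pi"] \arrow[d,"q"'] & W \arrow[d,"p"]\\
T \arrow[r,"i"] & X.
\end{tikzcd}
\]
As $V'\to V$ is birational, the cone of $\sO_V\to R\pi_*\sO_{V'}$ has smaller support. Induction and \eqref{eq:push} give
\[
t_p(\sO_V)=t_p(R\pi_*\sO_{V'})=t_{iq}\circ Rp_*(\pi^\sharp).
\]
The complex $Rq_*\sO_{V'}$ is perfect because $q$ is proper and flat, and $T$ is projective over $X$. So Lemma~\ref{lem:trans} applies, and $t_{iq}=t_i\circ Ri_*(t_q)$. Finally $t_i=0$ by Lemma~\ref{lem:generic}(ii), since $i$ is not dominant.
\end{proof}

\begin{proposition}\label{prop:key}
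Let $X\xleftarrow{r}Z\xrightarrow{s}Y$ be proper birational morphisms of integral separated schemes, with $X$ and $Y$ regular. Let $\epsilon\colon Ls^*Rs_*\sO_Z\to\sO_Z$ be the counit. Then
\[
t_r\circ Rr_*(Ls^*t_s)=t_r\circ Rr_*(\epsilon).
\]
\end{proposition}

\begin{proof}
Let $W$ be the derived fiber product of $Z$ with itself over $Y$, with second projection $q\colon W\to Z$ and diagonal $\delta\colon Z\to W$. The cohomology sheaves of $\sO_W$ are the coherent sheaves $\mathcal{T}or_j^{\sO_Y}(\sO_Z,\sO_Z)$ on the classical fiber product. Only finitely many are nonzero, because $Y$ is regular.

Base change identifies the algebra $Rq_*\sO_W$ with $Ls^*Rs_*\sO_Z$, which is the pullback of a bounded complex of vector bundles on $Y$. Under this identification $t_q=Ls^*t_s$, since traces commute with pullback. Also $Rq_*(\delta^\sharp)=\epsilon$, since both are adjoint to the identity of $Rs_*\sO_Z$.

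The morphism $\delta^\sharp\colon\sO_W\to R\delta_*\sO_Z$ is an isomorphism over a dense open subset of $X$, so Lemma~\ref{lem:vanish} applies to its cone. Using Lemma~\ref{lem:trans}, then this vanishing, and then \eqref{eq:push}, we get
\[
t_r\circ Rr_*(t_q)=t_{rq}(\sO_W)=t_{rq}(R\delta_*\sO_Z)=t_r\circ Rr_*Rq_*(\delta^\sharp).\qedhere
\]
\end{proof}

\section{Thrifty equivalences of snc pairs}\label{sec:snc}

\subsection{A common open set}

We use thriftiness in the following form, which passes to boundary divisors. The reformulation through a common open set comes from \cite[\S3.1]{God}.

\begin{definition}
A \emph{roof} between snc pairs $(X,\sum_{i=1}^ND_i^X)$ and $(Y,\sum_{i=1}^ND_i^Y)$ consists of a reduced scheme $Z$, proper morphisms $X\xleftarrow{r}Z\xrightarrow{s}Y$, and a dense open $U\subseteq Z$ such that:
\begin{enumerate}
\item[(i)] $r$ and $s$ identify $U$ with open subsets of $X$ and $Y$ that contain the generic points of all strata;
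\item[(ii)] $D_i^X\cap U=D_i^Y\cap U$ for every $i$.
\end{enumerate}
We write $\Delta_Z$ for the reduced closure of $\Delta_X\cap U$ in $Z$, and $\sI\subseteq\sO_Z$ for its ideal sheaf.
\end{definition}

Note that $r^{-1}(r(U))=U$: the open set $U$ is dense in the left side, and it is closed there as the image of a section of a separated morphism. The same holds for $s$. Note also that $Z$ is a disjoint union of integral schemes, one over each component of $X$.

\begin{lemma}\label{lem:roof}
In the situation of Theorem~\ref{thm:main}, the reduction of $Z$ is a roof.
\end{lemma}

\begin{proof}
Number the irreducible components of $\Delta_X$ and $\Delta_Y$ so that their strict transforms agree. Let $U$ be the locus where both $r$ and $s$ are local isomorphisms. Being separated and birational, they restrict to open immersions on $U$. As $r$ is thrifty, it is an isomorphism over the generic point of any stratum of $X$. The preimage of that point is then the generic point of a stratum of the snc locus of $(Z,\Delta_Z)$. As $s$ is thrifty, this preimage lies in $U$. The strata of $Y$ are treated symmetrically.
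\end{proof}

\subsection{The trace with a boundary}

The next lemma rests on the familiar fact that the log canonical centers of an snc pair are its strata; compare \cite[\S2.1]{Kol}. We include the computation because there is no ground field.

\begin{lemma}\label{lem:theta}
For every roof there is a unique morphism $\theta\colon Rr_*\sI\to\sO_X(-\Delta_X)$ that is the identity over $U$.
\end{lemma}

\begin{proof}
We may assume $X$ and $Z$ are integral. Uniqueness follows from Lemma~\ref{lem:generic}(ii). For existence we may assume $Z$ is normal: its normalization is finite by excellence, and $\sI$ pulls back into the corresponding ideal there.

We recall the standard description of $r^!\sO_X$ (see \cite[\S2]{CR15}). It has no cohomology in negative degrees. Its cohomology sheaf in degree $0$ is reflexive and canonically trivial on $U$, so it equals $\sO_Z(K)$ for a Weil divisor $K$ supported outside $U$. Let $E\subset Z$ be a prime divisor, and suppose $\sO_{Z,E}=P/(h_1,\dots,h_{m+1})$, where $P$ is a local ring of $\mathbb{A}^{m+1}_X$ with coordinates $y_0,\dots,y_m$. Then
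\begin{equation}\label{eq:jac}
\ord_EK=\ord_E\det(\partial h_i/\partial y_j).
\end{equation}

We claim that $K+\Delta_Z-r^*\Delta_X\ge0$. Granting this, we take $\theta$ to be adjoint to
\[
\sI=\sO_Z(-\Delta_Z)\subseteq\sO_Z(K-r^*\Delta_X)\longrightarrow r^!\sO_X(-\Delta_X).
\]

A prime divisor $E$ that meets $U$ has coefficient $0$ in the claim. Suppose $E$ misses $U$, and let $x\in X$ be the image of its generic point. Choose regular parameters $x_1,\dots,x_n$ at $x$ such that $\Delta_X$ is defined by $x_1\cdots x_k$. Since $x\notin U$, it is not the generic point of a stratum, and so $k<n$. Write $x_i=u_i\varpi^{a_i}$ in $\sO_{Z,E}$, with $\varpi$ a uniformizer, $u_i$ a unit and $a_i\ge1$.

Choose a surjection $P\to\sO_{Z,E}$ from a local ring of some $\mathbb{A}^{m+1}_X$ with $y_0\mapsto\varpi$ and $y_i\mapsto u_i$ for $1\le i\le n$. Both rings are regular and $r$ is birational, so the kernel is minimally generated by $m+1$ elements. It contains
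\[
h_i=x_i-y_iy_0^{a_i},\qquad 1\le i\le n.
\]
Modulo $y_0$ these become $x_1,\dots,x_n$, which are part of a regular system of parameters of $P/(y_0)$. Hence the $h_i$ are independent modulo $\mathfrak{m}_P^2$, and they extend to generators $h_1,\dots,h_{m+1}$ of the kernel. Their differentials relative to $X$ are
\[
dh_i=-y_0^{a_i}\Bigl(dy_i+a_iy_i\frac{dy_0}{y_0}\Bigr),\qquad 1\le i\le n.
\]
So $dh_1\wedge\dots\wedge dh_n$ is divisible by $y_0^{a_1+\dots+a_n-1}$, and \eqref{eq:jac} gives
\[
\ord_EK\ge a_1+\dots+a_n-1\ge a_1+\dots+a_k=\ord_Er^*\Delta_X.\qedhere
\]
\end{proof}

\subsection{Invariance of cohomology}

Since $f$ and $g$ need not be proper, we cannot deduce one half of Theorem~\ref{thm:main} from the other by duality on $S$. The following formulation covers both.

\begin{proposition}\label{prop:invariance}
Consider a roof with $X$ and $Y$ separated. Let $\Phi_X$ and $\Phi_Y$ be exact functors from $\Db(X)$ and $\Db(Y)$ to one triangulated category, with an isomorphism of exact functors $\Phi_XRr_*\simeq\Phi_YRs_*$ on $\Db(Z)$. Then the composite
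\[
\alpha\colon\Phi_Y(\sO_Y(-\Delta_Y))\xrightarrow{\Phi_Y(s^\sharp)}\Phi_Y(Rs_*\sI)\simeq\Phi_X(Rr_*\sI)\xrightarrow{\Phi_X(\theta)}\Phi_X(\sO_X(-\Delta_X))
\]
is an isomorphism.
\end{proposition}

\begin{proof}
We identify $\Phi_XRr_*$ with $\Phi_YRs_*$, call this functor $\Phi_Z$, and use induction on $N$.

\emph{The case $N=0$.} We may assume the schemes are integral. Here $\theta=t_r$ by uniqueness. Applying $\Phi_Y$ to the unit $Rs_*\sO_Z\to Rs_*Ls^*Rs_*\sO_Z$ gives a morphism
\[
u\colon\Phi_Z(\sO_Z)\longrightarrow\Phi_Z(Ls^*Rs_*\sO_Z).
\]
The triangle identity and the naturality of the unit give
\[
\Phi_Z(\epsilon)\circ u=\id
\quad\text{and}\quad
\Phi_Z(Ls^*t_s)\circ u=\Phi_Y(s^\sharp)\circ\Phi_Y(t_s).
\]
Apply $\Phi_X$ to Proposition~\ref{prop:key} and precompose with $u$. The result is $\alpha\circ\Phi_Y(t_s)=\Phi_X(t_r)$. Setting $\beta=\Phi_Y(t_s)\circ\Phi_X(r^\sharp)$, we obtain
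\[
\alpha\beta=\Phi_X(t_r\circ r^\sharp)=\id,
\]
because $t_r\circ r^\sharp$ is an endomorphism of $\sO_X$ that is the identity on $U$. By symmetry $\beta\alpha=\id$.

\emph{The inductive step.} Write $D^X=D_N^X$ and $\Delta'_X=\Delta_X-D^X$, and likewise on $Y$. Let $D^Z$ be the reduced closure of $D^X\cap U$ in $Z$. There are two roofs with $N-1$ divisors:
\begin{itemize}
\item $X\leftarrow Z\to Y$ with boundaries $\Delta'_X$ and $\Delta'_Y$, giving $\sI'$, $\theta'$ and $\alpha'$;
\item $D^X\leftarrow D^Z\to D^Y$ with the restrictions of these boundaries, giving $\sI''$, $\theta''$ and $\alpha''$.
\end{itemize}
The second is a roof because its strata are among the original ones. For it we precompose $\Phi_X$ and $\Phi_Y$ with pushforward from $D^X$ and $D^Y$. By induction, $\alpha'$ and $\alpha''$ are isomorphisms.

The restriction map $\sI'\to\sO_{D^Z}$ has kernel $\sI$. Its image $\sQ$ is contained in $\sI''$ and equals $\sI''$ over $U$. Consider the diagram
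\[
\begin{tikzcd}
Rr_*\sI \arrow[r] \arrow[d,"\theta"] & Rr_*\sI' \arrow[r] \arrow[d,"\theta'"] & Rr_*\sQ \arrow[r,"+1"] \arrow[d,dashed,"\gamma"] & {}\\
\sO_X(-\Delta_X) \arrow[r] & \sO_X(-\Delta'_X) \arrow[r] & \sO_{D^X}(-\Delta'_X) \arrow[r,"+1"] & {}
\end{tikzcd}
\]
whose rows are distinguished triangles. The left square commutes over $U$, so it commutes by Lemma~\ref{lem:generic}(ii). Choose $\gamma$ completing it to a morphism of triangles. Over $U$, the map $\gamma$ must be the identity. Lemma~\ref{lem:generic}(ii), now applied with $D=D^X$ to each component $T$ of $D^Z$, shows that $\gamma$ is the composite
\[
Rr_*\sQ\longrightarrow Rr_*\sI''\xrightarrow{\ \theta''\ }\sO_{D^X}(-\Delta'_X).
\]

On $Y$, pullback of functions gives a morphism from the triangle of
\[
0\to\sO_Y(-\Delta_Y)\to\sO_Y(-\Delta'_Y)\to\sO_{D^Y}(-\Delta'_Y)\to0
\]
to the triangle $Rs_*\sI\to Rs_*\sI'\to Rs_*\sQ\xrightarrow{+1}$. Its third component, followed by $Rs_*\sQ\to Rs_*\sI''$, is pullback along $D^Z\to D^Y$. Apply $\Phi_Y$ to this morphism, apply $\Phi_X$ to the diagram above, and compose. We obtain a morphism of distinguished triangles with components $\alpha$, $\alpha'$ and $\alpha''$. The last two are isomorphisms, hence so is $\alpha$.
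\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:roof} provides a roof over $S$; put $h=fr=gs$. For the first assertion take $\Phi_X=Rf_*$ and $\Phi_Y=Rg_*$, so that $\Phi_XRr_*\simeq Rh_*\simeq\Phi_YRs_*$. For the second take
\[
\Phi_X=Rf_*R\sHom(-,\omega_X),\qquad\Phi_Y=Rg_*R\sHom(-,\omega_Y),
\]
with values in the opposite of the derived category of $S$. Grothendieck duality for the proper morphisms $r$ and $s$ gives
\[
\Phi_XRr_*\simeq Rh_*R\sHom(-,r^!\omega_X)\simeq Rh_*R\sHom(-,s^!\omega_Y)\simeq\Phi_YRs_*.
\]
Here $\Phi_X(\sO_X(-\Delta_X))=Rf_*\omega_X(\Delta_X)$, and similarly on $Y$.

In both cases $\alpha$ is defined whether or not $X$ and $Y$ are separated, and it commutes with restriction to open subsets of $S$. To check that it is an isomorphism we may therefore assume $S$ is affine. Then $X$ and $Y$ are separated, and Proposition~\ref{prop:invariance} applies.
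\end{proof}

\section{Application to rational pairs}\label{sec:rational}

Let $S$ be a reduced, equidimensional excellent scheme with a dualizing complex, and let $\Delta_S$ be a reduced Weil divisor with no component in the singular locus.

\begin{definition}[{\cite[Def.~2.78]{Kol}, \cite[\S5]{God}}]
A \emph{resolution} of $(S,\Delta_S)$ is a proper birational morphism $f\colon X\to S$ such that $X$ and $\Delta_X=f_*^{-1}\Delta_S$ form an snc pair. It is \emph{rational} if the natural map $\sO_S(-\Delta_S)\to Rf_*\sO_X(-\Delta_X)$ is an isomorphism and $R^if_*\omega_X(\Delta_X)=0$ for $i>0$.
\end{definition}

\begin{proof}[Proof of Corollary~\ref{cor:rational}]
Let $f\colon X\to S$ and $g\colon Y\to S$ be thrifty resolutions, and let $U\subseteq S$ be the largest open set over which both are isomorphisms. At the generic point of a stratum of $X$, the morphism $f$ is a local isomorphism. The image of that point is thus the generic point of a stratum of the snc locus of $(S,\Delta_S)$, and so it lies in $U$. The same holds for $Y$. Hence the reduced closure of $U$ in $X\times_SY$ is a roof.

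The proof of Theorem~\ref{thm:main} applies to this roof. It gives $R^if_*\omega_X(\Delta_X)\simeq R^ig_*\omega_Y(\Delta_Y)$ for all $i$, and an isomorphism
\[
\alpha\colon Rg_*\sO_Y(-\Delta_Y)\longrightarrow Rf_*\sO_X(-\Delta_X)
\]
that is the identity over $U$. A morphism $\sO_S(-\Delta_S)\to Rf_*\sO_X(-\Delta_X)$ is the same as a map of sheaves to $f_*\sO_X(-\Delta_X)$, so it is determined by its restriction to $U$. Therefore $\alpha$ is compatible with the two natural maps from $\sO_S(-\Delta_S)$. It follows that $f$ is rational exactly when $g$ is.
\end{proof}

\begin{thebibliography}{DLMV25}

\bibitem[Ama26]{Ama}
G.~Amazeen, \emph{Higher direct images of the structure sheaf over a Dedekind domain}, arXiv:2602.13881.

\bibitem[CR11]{CR11}
A.~Chatzistamatiou and K.~R\"ulling, \emph{Higher direct images of the structure sheaf in positive characteristic}, Algebra Number Theory \textbf{5} (2011), 693--775.

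\bibitem[CR15]{CR15}
A.~Chatzistamatiou and K.~R\"ulling, \emph{Vanishing of the higher direct images of the structure sheaf}, Compos. Math. \textbf{151} (2015), 2131--2144; arXiv:1404.1827.

\bibitem[DLMV25]{DLMV}
T.~De~Deyn, P.~Lank, K.~Manali~Rahul and S.~Venkatesh, \emph{Measuring birational derived splinters}, arXiv:2510.26648.

\bibitem[God22]{God}
C.~Godfrey, \emph{Higher direct images of snc ideal sheaves}, arXiv:2207.01142.

\bibitem[Ill71]{Ill}
L.~Illusie, \emph{Complexe cotangent et d\'eformations I}, Lecture Notes in Math. 239, Springer, 1971.

\bibitem[IY24]{IY}
S.~Ishii and K.~Yoshida, \emph{On vanishing of higher direct images of the structure sheaf}, arXiv:2410.15282.

\bibitem[Kol13]{Kol}
J.~Koll\'ar, \emph{Singularities of the minimal model program}, with the collaboration of S.~Kov\'acs, Cambridge Tracts in Math. 200, Cambridge University Press, 2013.

\bibitem[Kov17]{Kov}
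S.~Kov\'acs, \emph{Rational singularities}, arXiv:1703.02269, in the version cited by \cite{God}.

\bibitem[Mac26]{Mac}
E.~MacBrough, \emph{Normal Macaulayfication}, arXiv:2611.35647.

\bibitem[Mat86]{Mat}
H.~Matsumura, \emph{Commutative ring theory}, Cambridge University Press, 1986.

\bibitem[RG71]{RG}
M.~Raynaud and L.~Gruson, \emph{Crit\`eres de platitude et de projectivit\'e}, Invent. Math. \textbf{13} (1971), 1--89.

\bibitem[TT90]{TT}
R.~W.~Thomason and T.~Trobaugh, \emph{Higher algebraic $K$-theory of schemes and of derived categories}, The Grothendieck Festschrift III, Birkh\"auser, 1990, 247--435.

\bibitem[To\"e14]{Toe}
B.~To\"en, \emph{Derived algebraic geometry}, EMS Surv. Math. Sci. \textbf{1} (2014), 153--240.

\end{thebibliography}

\end{document}
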